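\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\p{\partial}
\def\na{\nabla}
\def\ve{\varepsilon}
\def\vt{\vartheta}
\def\si{\sigma}
\def\dl{\delta}
\def\la{\lambda}
\def\ls{\lesssim}
\def\D{\mathcal D}
\def\jy{\langle y\rangle}
\def\jx{\langle x\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title{\bf Sharp decay and large time behavior for the defocusing nonlinear Schr\"odinger equation below the critical long-range power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\centerline{\bf Abstract}\medskip

We study the defocusing nonlinear Schr\"odinger equation on $\mathbb R^d$ with a power $1<p<1+2/d$. In this range the nonlinear phase grows like a power of time, and it has been an open question whether general small solutions decay pointwise at the linear rate $t^{-d/2}$. We prove that they do, and find their uniform asymptotics, for $2<p<3$ if $d=1$, for $\frac74<p<2$ if $d=2$, and for $\frac85<p<\frac53$ if $d=3$. The data need only be small in a weighted $L^2$ space. For every $d$ and every $1<p<1+2/d$, we also prove two-sided pointwise bounds and modified scattering for an open set of large outgoing data without zeros. The solution is treated as an expanding compressible fluid, for which the expansion acts as a damping term in weighted energy estimates.

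\medskip
{\bf Keywords:} Nonlinear Schr\"odinger equation, long-range nonlinearity, expanding flow, vacuum, weighted energy estimates, modified scattering

\section{Introduction}

This paper is about the large time behavior of solutions to
\begin{equation}\label{nls}
i\p_tu+\tfrac12\Delta u=|u|^{p-1}u,\qquad u(0,x)=u_0(x),\qquad x\in\mathbb R^d,\qquad 1<p<1+\tfrac2d .
\end{equation}
Throughout, $\si=(p-1)/2$ and $b=d\si\in(0,1)$. By \cite{Ts}, each $u_0\in L^2$ gives a unique solution in $C(\mathbb R;L^2)\cap L^{4(p+1)/(d(p-1))}_{loc}(\mathbb R;L^{p+1})$, and its $L^2$ norm is conserved. If $u$ decays like a free wave, the potential $|u|^{p-1}$ has size $t^{-b}$. Gronwall's inequality then allows weighted norms to grow like $\exp(Ct^{1-b})$, which is far too fast to recover the decay.

To describe the solution, take $R(t)=t$ or $R(t)=1+Lt$ with $L>0$, and define $v$ by
\begin{equation}\label{lens}
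u(t,x)=R^{-d/2}\exp\Big(\frac{iR'|x|^2}{2R}\Big)\,v\Big(t,\frac xR\Big).
\end{equation}
Our main result is as follows.

\begin{theorem}\label{t1}
Let $d\in\{1,2,3\}$, $1+\frac3{d+2}<p<1+\frac2d$ and $R(t)=t$. There are $\ve_0,\dl_0,C>0$ such that the following holds whenever $\ve=\|\jx^2u_0\|_{L^2}\le\ve_0$.

{\rm(i)} For all $t>0$,
\begin{equation}\label{decay}
\|u(t)\|_{L^\infty}\le C\ve\,t^{-d/2}.
\end{equation}

{\rm(ii)} There are a continuous $W\in L^2\cap L^\infty$ with $\|W\|_{L^2}=\|u_0\|_{L^2}$ and a continuous real function $\phi$ such that, for $t\ge1$,
\begin{equation}\label{asym}
\|v(t)-We^{i\phi(t)}\|_{L^2\cap L^\infty}\le C\ve t^{-\dl_0},\qquad
\Big\|\phi(t)+\frac{t^{1-b}}{1-b}|W|^{p-1}\Big\|_{L^\infty}\le Ct^{1-b-\dl_0}.
\end{equation}

{\rm(iii)} If $d=2,3$, or if $d=1$ and $p\ge\frac{11}5$, there is $W_+$ with $|W_+|=|W|$ such that
\begin{equation}\label{dollard}
v(t)-W_+\exp\Big(-i\frac{t^{1-b}}{1-b}|W_+|^{p-1}\Big)\longrightarrow0\quad\text{in }L^2\quad\text{as }t\to\infty .
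\end{equation}
This convergence is also uniform if $p\ge\frac73$, $p\ge\frac95$, $p\ge1.61$ for $d=1,2,3$ respectively.
\end{theorem}

We make some comments on this theorem and on earlier work.

\begin{remark}
The rate in \eqref{decay} is exact for every $u_0\ne0$, because \eqref{asym} gives $t^{d/2}\|u(t)\|_{L^\infty}\to\|W\|_{L^\infty}>0$.
\end{remark}

\begin{remark}
Free scattering fails for $p\le1+2/d$, see \cite{Ba}. At the critical power $p=1+2/d$, modified wave operators were constructed in \cite{Oz,GO}, and Hayashi and Naumkin \cite{HN} proved sharp decay and modified scattering for all small data in weighted Sobolev spaces when $d\le3$. Theorem \ref{t1} carries their conclusion below the critical power.
\end{remark}

\begin{remark}
For $p<1+2/d$, the pseudo-conformal law gives the linear decay rate in $L^q$ for $2\le q\le p+1$, and the rescaled density has a weak limit, see \cite{CCH}. The closest result on the Cauchy problem is that of Hayashi, Kaikina and Naumkin \cite{HKN}, which is one-dimensional and uses analyticity and non-vanishing hypotheses. The recent papers \cite{SW,KM} solve the final state problem, in which the asymptotic profile is prescribed. Shen and Wu \cite{SW} treat all $d$ and all $1<p<1+2/d$ for a class of small non-vanishing profiles, and Kawamoto and Mizutani \cite{KM} treat large profiles for $d=1$. To our knowledge, the literature contains no proof of \eqref{decay} for all small data, even in the Schwartz class, for any $p<1+2/d$.
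\end{remark}

\begin{remark}
We do not treat general small data when $p\le1+\frac3{d+2}$ or $d\ge4$, and we do not claim that this bound is optimal. For $d=1$ it has a simple heuristic meaning. Within the diffraction length $t^{-1/2}$ of a simple zero of $v$, the nonlinear phase is of size $t^{1-b}|v|^{p-1}\approx t^{2-p}$, and this is small only if $p>2$. For $p<1+\frac4{d+4}$, scaling makes $\|\jx^2u_0\|_{L^2}$ arbitrarily small, so Theorem \ref{t1} would become a statement about all large data.
\end{remark}

The restriction on $p$ comes from the zeros of $v$. When there are none, we can treat every power and dimension. For $b\le\frac12$ the phase in \eqref{dollard} needs corrections. Given a function $W$ without zeros, set $\phi_0=0$, $h_0=\log|W|$ and
\begin{equation}\label{iter}
\begin{aligned}
\phi_j(t)&=-\int_0^t\Big(\frac{|\na\phi_{j-1}|^2}{2R^2}+R^{-b}e^{2\si h_{j-1}}\Big)ds,\\
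h_j(t)&=h_0+\int_t^\infty R^{-2}\Big(\na\phi_j\cdot\na h_{j-1}+\frac12\Delta\phi_j\Big)ds .
\end{aligned}
\end{equation}

\begin{theorem}\label{t2}
Let $d\ge1$ and $1<p<1+\frac2d$. Fix integers $n>\frac d{p-1}$ and $J\ge2n+4d+\frac4b$, and let $M\ge1$. There is $L_0$ with the following property. Suppose that $L\ge L_0$, $R(t)=1+Lt$ and $u_0=e^{iL|x|^2/2}v_0$, where
\begin{equation}\label{data}
\sum_{|\alpha|\le d}\|\jx^n\p^\alpha v_0\|_{L^\infty}+\sum_{d<|\alpha|\le J}\|\jx^n\p^\alpha v_0\|_{L^2}\le M,\qquad \jx^n|v_0|\ge\frac1M .
\end{equation}
Then
\begin{equation}\label{two}
\frac{|v_0(x/R)|}{2R^{d/2}}\le|u(t,x)|\le\frac{3|v_0(x/R)|}{2R^{d/2}}\qquad\text{for }t\ge0,\ x\in\mathbb R^d .
\end{equation}
Moreover, there are $C,\dl_0>0$ and a continuous $W$ without zeros such that $\phi_{j_*}$, with $j_*=\lfloor1/b\rfloor$, is well defined by \eqref{iter} and
\begin{equation}\label{asym2}
|v(t,y)-W(y)e^{i\phi_{j_*}(t,y)}|\le CR^{-\dl_0}\jy^{-n}.
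\end{equation}
\end{theorem}

\begin{remark}
An example is $v_0=c\jx^{-n}+f$, where $c\neq0$ and $f$ is any Schwartz function for which $v_0$ has no zeros. Data of this kind were used by Cazenave and Naumkin \cite{CN} at the critical power, and in \cite{CHN} for dissipative subcritical equations.
\end{remark}

We now describe the proofs. Up to the quantum pressure, $|u|^2$ and $\na\arg u$ solve the isentropic Euler equations with adiabatic exponent $\gamma=(p+1)/2$. For $d=3$, the range $1<p<\frac53$ corresponds to $1<\gamma<\frac43$. In that range Xu and Yin \cite{XY} proved that a gas in a ball of radius $1+Lt$ stays close to the flow $Lx/R$ and has density comparable to $R^{-3}$. We use their main idea. Along the expanding flow, the expansion appears as a damping term. Energy estimates built on the material derivative, with different time weights for density and velocity, then give the exact size of the density. A related mechanism in the whole space is due to Serre \cite{Se} and Grassin \cite{Gra}.

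To apply the idea to \eqref{nls} we write $v=ae^{i\phi}$ with a complex amplitude, as Grenier \cite{Gr} did. Combined with the spatial weights of \cite{CN}, and with a phase iteration of the kind used by Ginibre and Velo \cite{GV} for Hartree equations, this gives Theorem \ref{t2}. In Theorem \ref{t1} the fluid may contain vacuum. There the symmetrizer degenerates (compare \cite{AC}) and the nonlinearity is not smooth. We deal with this in three steps.

\begin{enumerate}
\item In the equation for $\phi$ we replace $|a|$ by $r=(|a|^2+\eta^2)^{1/2}$. The floor $\eta(t)$ decreases just fast enough for the error to be integrable in time.
\item We add a viscous term to the same equation and compensate for it in the equation for $a$. With a constant coefficient, this device is due to Besse, Carles and M\'ehats \cite{BCM}. Our coefficient depends on $|a|$ and $t$, and it lets the estimates close with two derivatives of $a$.
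\item We add $\int|\na a|^4/r^2$ to the energy. This term can grow as the floor is lowered, and an integration by parts identity gives a precise bound for the rate. Comparing that rate with the damping gives the condition $p>1+\frac3{d+2}$.
\end{enumerate}

Section 2 contains the equation for $v$, its regularization and two weighted inequalities. Section 3 introduces the amplitude and the phase. Section 4 proves the second order energy estimates in the presence of vacuum, and Section 5 the higher order estimates in its absence. The two theorems are proved in Section 6.

\section{The expanding frame and some preliminaries}

We write $\|\cdot\|_q$ for the $L^q(\mathbb R^d)$ norm and $H^\infty=\bigcap_kH^k$. With $y=x/R$, the substitution \eqref{lens} turns \eqref{nls} into the case $\iota=0$ of
\begin{equation}\label{veq}
i\p_tv+\frac1{2R^2}\Delta_yv=R^{-b}F_\iota(v),\qquad F_\iota(v)=(|v|^2+\iota^2)^\si v .
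\end{equation}
All estimates will be proved for smooth solutions with small $\iota>0$, with constants independent of $\iota$.

In the next two lemmas, $a\in H^\infty(\mathbb R^d;\mathbb C)$, $0<\iota\le\eta$, and
\begin{equation}\label{rAN}
r=(|a|^2+\eta^2)^{1/2},\quad r_\iota=(|a|^2+\iota^2)^{1/2},\quad A=\|\na^2a\|_2,\quad N=\big\||\na a|^2/r\big\|_2 .
\end{equation}
The first lemma uses an integration by parts familiar from estimates for square roots, cf.\ \cite{LV}.

\begin{lemma}\label{hardy}
Let $\frac14<\si<1$. With $C$ depending only on $d$ and $\si$,
\begin{gather}
\big\|r_\iota^{2\si-1}|\na a|^2\big\|_2\le C\|r_\iota^{2\si}\na^2a\|_2,\qquad
\big\|r_\iota^{2\si-1}r^{-2\si}|\na a|^2\big\|_2\le C(A+N),\label{h1}\\
2\int\frac{\eta^2|\na a|^4}{r^4}\le N^2+CAN.\label{h2}
\end{gather}
\end{lemma}

\begin{proof}
Let $w=w(|a|^2)$ be smooth and positive. Integrating $\dv\big(w|\na a|^2\re(\bar a\na a)\big)$ gives
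\begin{equation}\label{ibp}
\Big|\int w|\na a|^4+\int2w'|\na a|^2|\re(\bar a\na a)|^2\Big|\le C\Big(\int w|\na a|^4\Big)^{1/2}\big\|w^{1/2}|a|\na^2a\big\|_2 .
\end{equation}
For $w=r_\iota^{4\si-2}$ we have $2w'=(4\si-2)w/r_\iota^2$. The left side is then at least $\min\{1,4\si-1\}\int w|\na a|^4$, which proves the first inequality in \eqref{h1}.

For $w=r_\iota^{4\si-2}r^{-4\si}$, the function $2w'$ has the additional term $-4\si w/r^2$. Since $w|a|^2\le1$, this term contributes at most $4\si N^2$, and the last norm in \eqref{ibp} is at most $A$. This proves the second inequality.

For $w=r^{-2}$, \eqref{ibp} gives $N^2\le2\int|\na a|^4(r^2-\eta^2)r^{-4}+CAN$, which is \eqref{h2}.
\end{proof}

\begin{lemma}\label{split}
Let $d\le3$, $E>0$ and $E\ge A+N$. Then $g=\big(|\na a|-(rE)^{1/2}\big)_+$ satisfies $\|g\|_4\le CE$.
\end{lemma}

\begin{proof}
On $\{g>0\}$ we have $|\na a|^2/r>E$. So this set has measure at most $N^2/E^2\le1$, and on it
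$$|\na g|\le|\na^2a|+\tfrac12(E/r)^{1/2}|\na a|\le|\na^2a|+|\na a|^2/r .$$
Hence $\|g\|_2\le\|g\|_4$ and $\|\na g\|_2\le E$. Now use $\|g\|_4\le C\|g\|_2^{1-d/4}\|\na g\|_2^{d/4}$.
\end{proof}

Next we specify the approximate solutions $v_\iota$ of \eqref{veq}.

For Theorem \ref{t1} we may assume $u_0\ne0$. The factorization of the free group shows that $e^{i\Delta/2t}v(t)$ is $i^{-d/2}$ times the unitary Fourier transform of $e^{-it\Delta/2}u(t)$. We choose nonzero $w_\iota\in H^\infty$ with $\|w_\iota\|_{H^2}\le C\ve$ and $w_\iota\to i^{-d/2}\hat u_0$ in $H^2$, and we require $e^{i\Delta/2t}v_\iota(t)\to w_\iota$ as $t\to0$.

For Theorem \ref{t2}, we obtain $v_\iota(0)\in C_0^\infty$ by mollifying $v_0$ at scale $\iota$ and multiplying by $\zeta(\iota^{1/n}y)$. Here $\zeta\in C_0^\infty$ equals $1$ on the unit ball.

\begin{lemma}\label{approx}
In both cases $v_\iota$ exists in $H^\infty$ as long as it is bounded. In the second case it is a Schwartz function. In the first case $\|v_\iota(t)\|_{H^2}\le C\ve$ for $0<t\le1$. If the $v_\iota$ are uniformly bounded on $(0,T]\times\mathbb R^d$, then $v_\iota(t)\to v(t)$ in $L^2$ for $0<t\le T$ as $\iota\to0$.
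\end{lemma}

\begin{proof}
After conjugation by the linear flow, \eqref{veq} is an ordinary differential equation in $H^k$, $k>d/2$. Its coefficient $R^{-b}$ is locally integrable on $[0,\infty)$. Local existence and continuation follow from Moser's estimate. Rapid decay propagates because $(|v_\iota|^2+\iota^2)^\si$ is a real potential with bounded derivatives. By \eqref{h1},
$$\|F_\iota(f)\|_{H^2}\le C(\|f\|_\infty+\iota)^{2\si}\|f\|_{H^2},$$
and Gronwall's inequality gives the bound on $(0,1]$.

For uniformly bounded solutions we have
$$\|F_\iota(v_\iota)-F_{\iota'}(v_{\iota'})\|_2\ls\|v_\iota-v_{\iota'}\|_2+\iota^{2\si}+\iota'^{2\si}.$$
So $v_\iota$ converges in $L^2$, uniformly on $(0,T]$. The limit gives, through \eqref{lens}, a solution $u\in C([0,T];L^2)$ of the Duhamel form of \eqref{nls}, with $\||u|^{p}\|_2\ls R^{-b}\in L^1(0,T)$. By the Strichartz estimates, $u$ lies in the uniqueness class of \cite{Ts}.
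\end{proof}

\section{Reformulation of problem (\ref{nls})}

We drop the index from $v_\iota$ and write $v=ae^{i\phi}$ with $\phi$ real, so that $|a|=|v|$. If
\begin{equation}\label{hj}
\p_t\phi+\frac{|\na_y\phi|^2}{2R^2}+\mathcal P=0
\end{equation}
for a real function $\mathcal P$, then \eqref{veq} is equivalent to
\begin{equation}\label{amp}
\p_ta+R^{-2}\Big(\na_y\phi\cdot\na_ya+\frac12a\Delta_y\phi\Big)=\frac i{2R^2}\Delta_ya+i\big(\mathcal P-R^{-b}r_\iota^{2\si}\big)a .
\end{equation}
In Section 5 we take $\mathcal P=R^{-b}r_\iota^{2\si}$. In the rest of this section and in Section 4, we work under the assumptions of Theorem \ref{t1}, with $R=t\ge1$, and make a different choice.

Set
$$\chi=1-\frac d4,\qquad\la_0=\frac{1-b}{2\si},\qquad\Pi=\max\{\la_0,1-b\}+\frac{\la_0}2 .$$
The hypothesis on $p$ implies $\frac14<\si<1$ and
\begin{equation}\label{Pi}
\Pi<\chi .
\end{equation}
Indeed, for $d=2,3$ we have $\Pi=\frac32\la_0$, and \eqref{Pi} is equivalent to $\si>\frac3{2d+4}$. For $d=1$ we have $\la_0<1-b<\frac12$. For a small $\dl>0$ put
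$$\la=\frac{1-b+\dl}{2\si},\qquad\kappa=\max\{\la,1-b\},\qquad\beta=\chi-\frac\la2-\dl,\qquad\Pi_\dl=\kappa+\frac\la2+\dl .$$
We fix $\dl$ so small that
\begin{equation}\label{par}
\beta-\kappa=\chi-\Pi_\dl\ge2\dl,\qquad\dl<\min\{\la,1-b\}.
\end{equation}
We also require $\Pi_\dl<b$ if $\Pi<b$, and $\Pi_\dl<b\chi$ if $\Pi<b\chi$. Constants may depend on $d$, $p$ and $\dl$.

We restrict to $1\le t\le\iota^{-1/\la}$ and take $\eta=t^{-\la}\ge\iota$ in \eqref{rAN}. Define
$$\mu=t^{-\dl}=t^{1-b}\eta^{2\si},\qquad K=t^\kappa,\qquad\Lambda=t^{1-b}r^{2\si},\qquad\nu=\frac\mu\Lambda\le1 .$$
When $|a|\le1$, the cases $2\si\le1$ and $2\si>1$ both give
\begin{equation}\label{K}
1/r\le K,\qquad\Lambda/r\le2K .
\end{equation}
We choose $\mathcal P=t^{-b}r^{2\si}-t^{-2}\nu\Delta_y\phi$ and $\phi|_{t=1}=0$.

\begin{lemma}\label{local}
Equation \eqref{hj} has a local solution with $\phi+\int_1^ts^{-b}\eta^{2\si}ds\in H^\infty$. The pair $(a,\phi)$ can be continued as long as $\|a\|_\infty$ and $\int\|\na\phi\|_\infty^2dt$ stay bounded. While $|a|\le1$, we have $\|\phi(t)\|_\infty\ls t^{1-b}$.
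\end{lemma}

\begin{proof}
The functions $r$ and $\nu$ are determined by $v$, and $r^{2\si}-\eta^{2\si}$ and $\nu-1$ lie in $H^\infty$. So \eqref{hj} is a semilinear equation, uniformly parabolic on bounded time intervals on which $v$ is bounded. Local existence is standard. The continuation criterion follows from the $H^k$ energy estimate and the bound $\||\na\phi|^2\|_{H^{k-1}}\ls\|\na\phi\|_\infty\|\na\phi\|_{H^{k-1}}$. The last claim follows from the maximum principle.
\end{proof}

We now pass to the variables $\tau=\log t$ and $\xi=\sqrt t\,y$. Until the end of Section 4, derivatives and norms are taken in $\xi$, and a prime on a function of time means $d/d\tau$. Put
$$\D_0=\p_\tau+\tfrac12\xi\cdot\na,\qquad\D=\D_0+\na\phi\cdot\na .$$
Thus $\D_0$ is $t\p_t$ at fixed $y$. In the original variables it is $t\p_t+x\cdot\na_x$, the scaled material derivative of the flow $x/t$. Equations \eqref{hj} and \eqref{amp} become
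\begin{align}
&\D_0\phi+\tfrac12|\na\phi|^2+\Lambda=\nu\Delta\phi,\label{ephi}\\
&\D a=\tfrac i2\Delta a-(\tfrac12+i\nu)a\Delta\phi+i\Gamma,\qquad\Gamma=t^{1-b}(r^{2\si}-r_\iota^{2\si})a.\label{ea}
\end{align}
The damping comes from the identities
\begin{equation}\label{comm}
\p_j\D=\D\p_j+\tfrac12\p_j+\na\p_j\phi\cdot\na,\qquad\frac d{d\tau}\int f=\int\Big(\D f+\big(\tfrac d2+\Delta\phi\big)f\Big).
\end{equation}
Since $\bar a\Gamma$ is real, \eqref{ea} also gives
\begin{equation}\label{er}
\D\log r=-\la\eta^2/r^2+O\big(|\na^2a|/r+|\na^2\phi|\big).
\end{equation}

\begin{lemma}\label{Gam}
We have $|\Gamma|\le\mu|a|$, $|\na\Gamma|\ls\mu|\na a|$ and $\|\na^2\Gamma\|_2\ls\mu(A+N)$.
\end{lemma}

\begin{proof}
The first bound follows from $0\le r^{2\si}-r_\iota^{2\si}\le\eta^{2\si}$. Regard $\Gamma$ as a function of $a\in\mathbb R^2$. We claim that
$$|\p_a\Gamma|\ls\mu,\qquad|\p_a^2\Gamma|\ls\mu\big(r^{-1}+r_\iota^{2\si-1}r^{-2\si}\big).$$
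For $|a|\le\eta$ we have $r\approx\eta$, and it suffices to differentiate the two terms of $\Gamma$ separately. For $|a|\ge\eta$, write $\Gamma=\si t^{1-b}\int_{\iota^2}^{\eta^2}(|a|^2+s)^{\si-1}a\,ds$. Then $|\p_a^k\Gamma|\ls t^{1-b}\eta^2r^{2\si-1-k}\le\mu r^{1-k}$. The lemma follows from the claim, the chain rule and \eqref{h1}.
\end{proof}

\section{The second order weighted energy estimates}

We use the weights $m=r/\Lambda$ and $\omega=r^2/\Lambda$. They satisfy $\omega=\Lambda m^2$ and $\omega\nu=\mu m^2$. Besides $A$ and $N$ from \eqref{rAN}, define
$$Y=\|m\na^2\phi\|_2,\qquad Z=\|\omega^{1/2}\na^3\phi\|_2,\qquad G=\|m\Delta\na^2\phi\|_2,$$
$$E=A+N+Y+Z,\qquad X=E+G,\qquad\vt=(KE)^{1/2}.$$
Here $E$ is the energy norm, $G$ measures the dissipation, and $\vt$ measures the nonlinear errors.

\begin{theorem}\label{t41}
There are $\vt_0,C>0$ such that, if
\begin{equation}\label{boot}
\|a\|_\infty\le1,\qquad\vt\le\vt_0\mu
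\end{equation}
on $[0,\tau_*]$, then
\begin{equation}\label{main}
\sup_{0\le\tau\le\tau_*}t^{2\beta}E^2+\int_0^{\tau_*}t^{2\beta}\mu G^2\,d\tau\le C\ve^2 .
\end{equation}
\end{theorem}

We assume \eqref{boot}, with $\vt_0$ small, throughout this section. Put $P_1=|\na a|/r$ and $P_2=P_1^2+|\na^2a|/r$. By \eqref{K},
\begin{equation}\label{P}
\|P_1\|_4\le\vt,\qquad\|P_2\|_2\le\vt^2,\qquad\|rP_2\|_2\le A+N .
\end{equation}
Each weight $w\in\{\Lambda,\nu,m,\omega\}$ is a power of $r$ times a function of time. Hence $|\na w|\ls wP_1$ and $|\na^2w|\ls wP_2$. We also need a truncated version of $N$:
$$Q=|\na a|^2,\qquad\Psi=\frac{Q^2}{r^2+Q},\qquad\tilde N^2=\int\Psi .$$

\begin{lemma}[Weighted Sobolev estimates]\label{sob}
We have
\begin{gather}
\|m\na^2\phi\|_\infty+\|m\na^3\phi\|_4\ls X,\qquad\|\na^2\phi\|_\infty\ls KX,\qquad E\|\na^2\phi\|_\infty\ls\vt^2X,\label{s1}\\
\big\||\na a||\na^3\phi|\big\|_2\ls\vt X,\label{s2}\\
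0\le N^2-\tilde N^2=\int\frac{Q^3}{r^2(r^2+Q)}\ls\vt^2E^2 .\label{s3}
\end{gather}
\end{lemma}

\begin{proof}
Let $B=\|m\na^2\phi\|_\infty+\|m\na^3\phi\|_4$ and $\psi=m\na^2\phi$. The Leibniz rule and \eqref{P} give $\|\Delta\psi\|_2\le G+C\vt B$ and $\|m\na^3\phi\|_4\le\|\na\psi\|_4+C\vt B$. Since $H^2\subset L^\infty\cap W^{1,4}$ for $d\le3$, we get $B\ls Y+G+\vt B$, and so $B\ls X$. The rest of \eqref{s1} follows from $1/m\le2K$.

With $g$ as in Lemma \ref{split},
$$|\na a||\na^3\phi|\le(E\Lambda/r)^{1/2}\omega^{1/2}|\na^3\phi|+2Kg\,m|\na^3\phi| .$$
The $L^2$ norm of the right side is $\ls\vt Z+KEB$, which proves \eqref{s2}.

Where $Q\le4rE$ we have $Q/r^2\le4\vt^2$, so this region contributes at most $4\vt^2N^2$ to \eqref{s3}. Elsewhere $|\na a|\le2g$, and the contribution is $\ls K^2\|g\|_4^4\ls\vt^4E^2$.
\end{proof}

Fix $j,k$ and put $z=\p_j\p_ka$ and $H=\p_j\p_k\phi$. Below, $\sum$ denotes the sum over $j$ and $k$. Differentiating \eqref{ea} and \eqref{ephi} twice, we obtain
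\begin{align}
\D z+z&=\tfrac i2\Delta z-(\tfrac12+i\nu)a\Delta H+i\p_j\p_k\Gamma+T_0,\label{ez}\\
\D H+H&=-2\si\omega^{-1}\re(\bar az)+\nu\Delta H-T_1+T_2-\na\p_j\phi\cdot\na\p_k\phi .\label{eH}
\end{align}
Here $T_0$ collects the commutators, $T_1=\p_a^2\Lambda\,(\p_ja,\p_ka)$, and $T_2=\p_j\p_k(\nu\Delta\phi)-\nu\Delta H$. They satisfy
\begin{equation}\label{T}
\begin{gathered}
|T_0|\ls|\na a||\na^3\phi|+rP_2|\na^2\phi|,\qquad|T_1|\ls\Lambda P_1^2,\qquad|\na T_1|\ls\Lambda P_1P_2,\\
|T_2|\ls\nu\big(P_1|\na^3\phi|+P_2|\na^2\phi|\big).
\end{gathered}
\end{equation}
By \eqref{P} and Lemma \ref{sob},
\begin{equation}\label{T2}
\|T_0\|_2+\|mT_2/\nu\|_2+\|P_1m\na^3\phi\|_2\ls\vt X .
\end{equation}
Also, any term bounded by $C\|\na^2\phi\|_\infty E^2$ is $O(\vt X^2)$, by \eqref{s1}. This covers the terms coming from $\Delta\phi$ in \eqref{comm}, from $\na^2\phi$ in \eqref{er}, and from the last term of \eqref{eH}. We use this without further mention.

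\begin{lemma}[Acoustic energy]\label{lF}
The quantity $F^2=A^2+\frac1{4\si}Z^2$ satisfies
$$\tfrac12(F^2)'+\chi F^2+\frac\mu{8\si}G^2\le C\mu E^2+C\vt X^2 .$$
\end{lemma}

\begin{proof}
Multiply \eqref{ez} by $\bar z$, take the real part and integrate. The term $\frac i2\Delta z$ drops out. Using $\nu|a|\le\mu m$, Lemma \ref{Gam} and \eqref{T2}, we get
\begin{equation}\label{eA}
\tfrac12(A^2)'+\chi A^2\le-\tfrac12\sum\int\re(\bar az)\Delta H+\mu AG+C\mu E^2+C\vt X^2 .
\end{equation}

Next, the gradient of \eqref{eH} reads
$$\D\na H+\tfrac32\na H=\na\big(-2\si\omega^{-1}\re(\bar az)-T_1+\nu\Delta H+T_2\big)+O(|\na^2\phi||\na^3\phi|).$$
We multiply this by $\omega\na H$ and integrate. There are four contributions.

(A) \emph{The weight.} We have $\omega=t^{b-1}r^{2-2\si}$ with $b<1$ and $\si<1$. So \eqref{er} gives the upper bound $\D\omega\le C\omega(|\na^2a|/r+|\na^2\phi|)$. Moreover
$$\int\frac\omega r|\na^2a||\na H|^2=\int\frac\Lambda r|\na^2a||m\na H|^2\ls KAX^2\le\vt^2X^2 .$$

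(B) \emph{The pressure.} Integration by parts gives
$$-2\si\int\omega\na H\cdot\na\big(\omega^{-1}\re(\bar az)\big)=2\si\int\re(\bar az)\Delta H+O\Big(\int|\na a||\na H||z|\Big).$$
The error is $O(\vt X^2)$ by \eqref{s2}.

(C) \emph{The term $T_1$.} Since $\omega\Lambda=r^2$, we have $\omega|\na H||\na T_1|\ls|\na a||\na H|\,rP_2$. The integral is $O(\vt X^2)$ by \eqref{s2} and \eqref{P}.

(D) \emph{The viscosity.} We integrate by parts and use $\omega\nu=\mu m^2$ and \eqref{T2}:
\begin{align*}
\sum\int\omega\na H\cdot\na(\nu\Delta H+T_2)
&=-\mu\sum\int\Big(m\Delta H+\frac{\na\omega}\omega\cdot m\na H\Big)\Big(m\Delta H+\frac{mT_2}\nu\Big)\\
&=-\mu G^2+O(\vt X^2).
\end{align*}

Together these give
$$\tfrac12(Z^2)'+(\chi+\tfrac12)Z^2+\mu G^2\le2\si\sum\int\re(\bar az)\Delta H+C\vt X^2 .$$
Divide by $4\si$ and add \eqref{eA}. The integrals containing $\Delta H$ cancel; this is where the defocusing sign is used. Finally, $\mu AG\le\frac\mu{8\si}G^2+2\si\mu A^2$.
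\end{proof}

\begin{lemma}[Velocity gradient]\label{lY}
We have $\frac12(Y^2)'+\chi Y^2\le C(A+N)Y+C\vt X^2$.
\end{lemma}

\begin{proof}
Multiply \eqref{eH} by $m^2H$ and integrate. Since $m=t^{b-1}r^{1-2\si}$,
$$\D\log m=-(1-b)+(2\si-1)\la\eta^2/r^2+O(P_2+|\na^2\phi|).$$
The first two terms have a nonpositive sum, because $(2\si-1)\la=1-b+\dl-\la\le1-b$. Also $\int P_2|mH|^2\ls\vt^2XY$.

The pressure terms satisfy $m\,|2\si\omega^{-1}\re(\bar az)+T_1|\ls rP_2$, so they contribute at most $C(A+N)Y$. The term $T_2$ is covered by \eqref{T2}. Finally,
$$\int m^2\nu H\Delta H\le-\int m^2\nu|\na H|^2+C\int|mH|\,P_1|m\na H|\le C\vt X^2 .\qedhere$$
\end{proof}

\begin{lemma}[Estimate near vacuum]\label{lN}
We have
$$\tfrac12(\tilde N^2)'+\big(\chi-\tfrac\la2\big)\tilde N^2\le CA(A+N)+C\mu E^2+C\vt X^2 .$$
\end{lemma}

\begin{proof}
Put $s=r^2+Q$ and $\mathcal J=\sum_j\re(i\p_j\bar a\,\na\p_ja)$. From \eqref{ea}, \eqref{comm}, \eqref{er} and Lemma \ref{Gam},
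\begin{align*}
\D Q&=-Q+\dv\mathcal J+O\big(Q|\na^2\phi|+r|\na a||\na^3\phi|+\mu Q\big),\\
\D r^2&=-2\la\eta^2+O\big(r|\na^2a|+r^2|\na^2\phi|\big).
\end{align*}
Moreover $\D\Psi=\Psi_Q\,\D Q-Q^2s^{-2}\,\D r^2$, where $\Psi_Q=2Q/s-Q^2/s^2\in[0,2Q/s]$. We integrate this term by term.

The damping term is $-Q\Psi_Q=-2\Psi+Q^3/s^2$. By \eqref{s3}, its integral is $-2\tilde N^2+O(\vt^2E^2)$.

The decrease of $\eta$ contributes $2\la\int\eta^2Q^2/s^2$. By \eqref{h2}, this is at most $\la N^2+CAN$.

For the dispersive terms we use $|\na\Psi_Q|\ls|\na a||\na^2a|/s+rQ|\na a|/s^2$ and $rQ^2/s^2\le Q/r$. After an integration by parts,
$$\Big|\int\Psi_Q\dv\mathcal J\Big|+\int\frac{rQ^2}{s^2}|\na^2a|\ls\int\Big(|\na^2a|^2+\frac Qr|\na^2a|\Big)\le A(A+N).$$

Since $r\Psi_Q\le2Q/r$, \eqref{s2} gives $\int r\Psi_Q|\na a||\na^3\phi|\ls\vt NX$. The remaining terms are bounded by $C(\mu+|\na^2\phi|)\Psi$. By \eqref{comm} we conclude that
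$$(\tilde N^2)'+\big(2-\tfrac d2\big)\tilde N^2\le\la N^2+CA(A+N)+C\mu E^2+C\vt X^2 .$$
By \eqref{s3} we may replace $\la N^2$ with $\la\tilde N^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t41}]
Let $\mathcal E=F^2+c\tilde N^2+c^2Y^2$ with $0<c<1$. We have $N\le\tilde N+C\vt E$ by \eqref{s3}, and
$$cA(A+\tilde N)+c^2(A+\tilde N)Y\le4\sqrt c\,\mathcal E .$$
Since $\chi-\frac\la2=\beta+\dl$, Lemmas \ref{lF}--\ref{lN} give
$$\tfrac12\mathcal E'+(\beta+\dl)\mathcal E+\frac\mu{8\si}G^2\le C\sqrt c\,\mathcal E+C\mu E^2+C\vt(E^2+G^2),$$
with $C$ independent of $c$. Fix $c$ so that $C\sqrt c\le\dl$. For small $\vt_0$ we have $\mathcal E\approx E^2$, and \eqref{boot} lets us absorb $C\vt G^2$. Hence
$$\mathcal E'+2\beta\mathcal E+\frac\mu{8\si}G^2\le C\mu\mathcal E .$$
At $\tau=0$ we have $\phi=0$ and $\eta=1$, so $E(0)\ls\ve$ by Lemma \ref{approx}. Since $\int_0^\infty\mu\,d\tau=1/\dl$, Gronwall's inequality proves \eqref{main}.
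\end{proof}

\section{Higher order weighted energy estimates without vacuum}

In this section we work under the assumptions of Theorem \ref{t2}, in the variables $(t,y)$, and $r$ stands for $r_\iota$. Take $\mathcal P=R^{-b}r^{2\si}$ and $\phi(0)=0$ in \eqref{hj}. Set $V=R^{b/2-1}\na\phi$ and $\theta=R^{-1-b/2}$. Then
\begin{equation}\label{sys}
\begin{cases}
\p_ta+\theta\big(V\cdot\na a+\frac12a\dv V\big)=\frac i2R^{-2}\Delta a,\\[2pt]
\p_tV+\big(1-\frac b2\big)\frac LRV+\theta\big(V\cdot\na V+\na r^{2\si}\big)=0 .
\end{cases}
\end{equation}
The second equation is damped, and the other coefficients are integrable: $R^{-2}\le\theta$ and $\int_0^\infty\theta\,dt=2/(bL)$. Given $v$, that equation is a Burgers equation with a Schwartz force. So, by Lemma \ref{approx}, $(a,V)$ exists in the Schwartz class as long as $a$ and $\na V$ are bounded.

Put $\ell_k=\min\{n,J-k\}$, $J_0=J-n-d$ and $e_k=|\na^ka|+r^{1-\si}|\na^kV|$. Note that $J_0\ge(J+1)/2$ and $J_0\ge2d+2$. Define
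\begin{gather*}
\mathcal H^2=\sum_{2d\le|\alpha|\le J}\int\jy^{2\ell_{|\alpha|}}\Big(|\p^\alpha a|^2+\frac{r^{2-2\si}}{4\si}|\p^\alpha V|^2\Big),\\
\mathcal M=\mathcal H+\sum_{k\le2d}\|\jy^ne_k\|_\infty+\|\jy^{-n}/r\|_\infty .
\end{gather*}

\begin{theorem}\label{t51}
If $L$ is large and $\iota$ is small, the solution of \eqref{sys} is global, and
\begin{equation}\label{pw}
e_k\le C\jy^{-n}\quad(k\le J_0),\qquad r\ge C^{-1}\jy^{-n},\qquad|\p_ta|\le C\theta\jy^{-n},
\end{equation}
with $C$ independent of $L$ and $\iota$.
\end{theorem}

\begin{proof}
We first check that $\mathcal M(0)\le M_1$, with $M_1$ independent of $\iota$ and $L$. We have $V(0)=0$, and the pointwise bounds on $a(0)$ follow from \eqref{data} and Sobolev's inequality. Consider a term of $\p^\alpha a(0)$, $|\alpha|\ge2d$. If more than $d$ derivatives fall on $v_0$, its weighted $L^2$ norm is bounded by \eqref{data}. Otherwise at least $d$ derivatives fall on the cutoff, and that factor is bounded in $L^2$. For $|y|\le\iota^{-1/n}$ the lower bound on $r$ follows from \eqref{data}. For other $y$ we have $r\ge\iota\ge\jy^{-n}$.

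Now assume $\mathcal M\le2M_1$ on $[0,T]$, and let constants depend on $M_1$. Then $r\ls1$ and $|\na r|\ls r$, so the values of $r$ on any unit ball are comparable. Sobolev's inequality on unit balls gives the first bound in \eqref{pw}. The second is part of the assumption, and the third follows from \eqref{sys}. In particular,
\begin{equation}\label{low}
|\na^ka|\ls r,\qquad r^{\si-1}|\na^ka|+|\na^kV|\ls\jy^{-n\si}\quad(k\le J_0),\qquad|\p_tr|\ls\theta r .
\end{equation}

Let $2d\le k=|\alpha|\le J$, $z=\p^\alpha a$ and $U=\p^\alpha V$. Then
\begin{gather*}
\p_tz+\theta\big(V\cdot\na z+\tfrac12a\dv U\big)=\tfrac i2R^{-2}\Delta z+\theta f_1,\\
\p_tU+\big(1-\tfrac b2\big)\tfrac LRU+\theta\big(V\cdot\na U+2\si r^{2\si-2}\re(\bar a\na z)\big)=\theta f_2 .
\end{gather*}
Here $f_1$ is a sum of products $\na^{k_1}V\,\na^{k_2}a$. The term $f_2$ is a sum of products $\na^{k_1}V\,\na^{k_2}V$ and $O(r^{2\si-j})\na^{k_1}a\cdots\na^{k_j}a$ with $j\ge2$. In each product $1\le k_i\le k$ and $\sum k_i=k+1$. So every factor except one of highest order obeys \eqref{low}, and
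$$|f_1|+r^{1-\si}|f_2|\ls\jy^{-n\si}\sum_{j\le k}e_j .$$
It follows that $\|\jy^{\ell_k}(|f_1|+r^{1-\si}|f_2|)\|_2\ls1$. For $j\ge2d$ we have used $\ell_k\le\ell_j$, and for $j<2d$ we have used $n\si>d/2$.

Multiply the two equations by $\jy^{2\ell_k}\bar z$ and $\frac1{4\si}\jy^{2\ell_k}r^{2-2\si}U$, take real parts, add and integrate. The damping term has a good sign. The transport terms and the time derivative of the weight contribute $O(\theta)$, by \eqref{low}. The two coupling terms combine to
$$\frac\theta2\int\jy^{2\ell_k}\re\big(\bar a\dv(zU)\big)=-\frac\theta2\int\re\big(z\,U\cdot\na(\jy^{2\ell_k}\bar a)\big)=O(\theta),$$
since $|a|+|\na a|\ls r^{1-\si}$. The dispersive term vanishes for $k=J$, where $\ell_J=0$. For $k<J$ it is at most $CR^{-2}\|\jy^{\ell_k}z\|_2\|\jy^{\ell_k-1}\na z\|_2\ls\theta$, since $\ell_k-1\le\ell_{k+1}$. Thus $\frac d{dt}\mathcal H^2\le C\theta$.

For $k\le2d$, \eqref{sys}, \eqref{pw} and \eqref{low} give
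$$|\p_t\na^ka|+\Big|\Big(\p_t+\big(1-\tfrac b2\big)\tfrac LR\Big)\big(r^{1-\si}\na^kV\big)\Big|\ls\theta\jy^{-n},\qquad|\p_t(\jy^{-n}/r)|\ls\theta .$$
Integrating in time, we get $\mathcal M\le M_1+CL^{-1/2}\le\frac32M_1$ for large $L$. A continuity argument completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

We return to the setting of Section 4 and regard all functions as functions of $(t,y)$. Put
$$\Theta(t,y)=\phi(t,y)+\int_1^ts^{-b}r(s,y)^{2\si}ds .$$

\begin{lemma}\label{inc}
Assume \eqref{boot} up to the time $t'$, where $1\le t\le t'\le2t$. Write $[f]=f(t',\cdot)-f(t,\cdot)$. Then
\begin{gather}
\|[a]\|_{L^q_y}\ls\ve t^{-2\dl}+\int_t^{t'}s^{-1-\dl}\|a(s)\|_{L^q_y}\,ds\qquad(q=2,\infty),\label{i1}\\
t^{1-b}\big\|[\,|a|^2]\big\|_{L^q_y}+\|[\Theta]\|_{L^q_y}\ls
\begin{cases}t^{\Pi_\dl-b},&q=2,\\ t^{\Pi_\dl-b\chi},&q=\infty.\end{cases}\label{i2}
\end{gather}
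\end{lemma}

\begin{proof}
In this proof, unlabelled norms and derivatives refer to the variable $\sqrt t\,y$. For times in $[t,2t]$ they are comparable to those of Section 4. By Theorem \ref{t41}, $E\ls\bar E:=\ve t^{-\beta}$ at these times. From \eqref{K} and \eqref{P},
$$\|\na^2a\|_2+\|\na a\|_4^2+\big\|\na^2|a|^2\big\|_2\ls\bar E,\qquad\|\na^2\phi\|_2+\|\na^2\Lambda\|_2\ls K\bar E .$$
By Lemma \ref{local}, $\|\na\phi\|_4^2\ls\|\phi\|_\infty\|\na^2\phi\|_2\ls t^{1-b}K\bar E$. Since $t^{1-b}\le K$, this gives $\|\na\phi\cdot\na a\|_2\ls K\bar E$. Now \eqref{ea} and \eqref{ephi} yield
\begin{equation}\label{dt}
\|\D_0a-i\Gamma\|_2+\big\|\D_0|a|^2\big\|_2\ls K\bar E,\qquad\|\D_0\Theta\|_2\ls t^{1-b}K\bar E .
\end{equation}

We integrate these bounds along the stream lines $y=\mathrm{const}$. First, $[a]=f_1+f_2$ with
$$\|f_1\|_2\ls K\bar E\le\ve t^{-2\dl},\qquad|f_2|\le\int_t^{t'}s^{-1-\dl}|a|\,ds .$$
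This proves \eqref{i1} for $q=2$. For $q=\infty$ we also use $\|\na^2[a]\|_2\ls\bar E$ and the inequality $\|f\|_{L^\infty(B)}\ls\|f\|_{L^2(B)}+\|\na^2f\|_{L^2(B)}$ on unit balls $B$.

In the same way,
$$\big\|[\,|a|^2]\big\|_2\ls K\bar E,\quad\big\|\na^2[\,|a|^2]\big\|_2\ls\bar E,\quad\|[\Theta]\|_2\ls t^{1-b}K\bar E,\quad\|\na^2[\Theta]\|_2\ls K\bar E .$$
Since $\|f\|_{L^2_y}=t^{-d/4}\|f\|_2$ and $1-b+\kappa-\beta-\frac d4=\Pi_\dl-b$, we get \eqref{i2} for $q=2$. For $q=\infty$ we use $\|f\|_\infty\ls\|f\|_2^{\chi}\|\na^2f\|_2^{1-\chi}$. Because $\kappa\ge1-b$, the two resulting exponents satisfy
$$1-b+\chi\kappa-\beta\le(1-b)\chi+\kappa-\beta=\Pi_\dl-b\chi .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
\emph{Continuation.} By Lemma \ref{approx}, \eqref{boot} holds strictly at $t=1$. As long as it holds, Theorem \ref{t41} and \eqref{par} give $\vt^2\le C\ve\mu^2$. Summing \eqref{i1} over dyadic intervals gives
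$$\|a(t)\|_\infty\le C\ve+C\int_1^ts^{-1-\dl}\|a(s)\|_\infty\,ds,$$
and hence $\|a(t)\|_\infty\le C\ve$. For small $\ve$ these bounds improve \eqref{boot}. Moreover $\|\na\phi\|_\infty^2\ls\|\phi\|_\infty\|\na^2\phi\|_\infty\ls K^2X$, which is integrable on bounded time intervals by \eqref{main}. By Lemma \ref{local}, all the estimates therefore hold on $[1,\iota^{-1/\la}]$. For $t\le1$ we use the $H^2$ bound in Lemma \ref{approx}. Letting $\iota\to0$ proves (i).

\emph{The profile.} On bounded time intervals, $a$ and $\phi$ are bounded in $H^2_{loc}$, uniformly in $\iota$. By \eqref{dt}, their time derivatives are bounded in $L^2_{loc}$. So they converge locally uniformly along a sequence $\iota\to0$. The limits, which we again call $a$ and $\phi$, satisfy $v=ae^{i\phi}$. By Fatou's lemma they satisfy \eqref{i2} and $\|[a]\|_{L^2\cap L^\infty}\ls\ve t^{-\dl}$. Hence there is a continuous $W$ with
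$$\|a(t)-W\|_{L^2\cap L^\infty}\ls\ve t^{-\dl},$$
and $\|W\|_2=\|u_0\|_2$ by conservation of mass. Put
\begin{equation}\label{Xi}
\Xi(t)=\phi(t)+\frac{t^{1-b}-1}{1-b}|W|^{2\si}=\Theta(t)-\int_1^ts^{-b}\big(r^{2\si}-|W|^{2\si}\big)ds .
\end{equation}
By \eqref{par}, $\Pi_\dl-b\chi\le1-b-\dl$, so \eqref{i2} gives $\|\Theta(t)\|_\infty\ls t^{1-b-\dl}$. Also $|r^{2\si}-|W|^{2\si}|\le|r^2-|W|^2|^\si\ls s^{-\si\dl}$. This proves (ii) with $\dl_0=\si\dl$.

\emph{The explicit phase.} The number $\Pi$ decreases with $p$, while $b$ increases. For $d=2,3$ we have $\Pi<\chi\le\frac12<b$. For $d=1$ and $p=\frac{11}5$ we have $\Pi=\frac{17}{30}<b=\frac35$. At $(d,p)=(1,\frac73)$, $(2,\frac95)$ and $(3,1.61)$, the inequality $\Pi<b\chi$ reads $\frac{11}{24}<\frac12$, $\frac38<\frac25$ and $\frac{51}{244}<\frac{183}{800}$. So, in each case of (iii), the corresponding exponent in \eqref{i2} is negative.

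Fix such a $q\in\{2,\infty\}$. For $c>0$, the set $\Omega_c=\{|W|\ge c\}$ has finite measure. On it,
$$\big|r^{2\si}-|W|^{2\si}\big|\le c^{2\si-2}\Big(\eta^2+\big||a|^2-|W|^2\big|\Big).$$
We have $t^{1-b}\eta^2\le t^{-\dl}$. By \eqref{i2}, $t^{1-b}\||a|^2-|W|^2\|_{L^q_y}$ decays like a negative power of $t$, and $\Theta(t)$ converges in $L^q_y$. So \eqref{Xi} shows that $\Xi(t)$ converges in every $L^q(\Omega_c)$ to a real function $\Xi_\infty$ on $\{W\neq0\}$. Put
$$W_+=W\exp\Big(i\Xi_\infty-i\frac{|W|^{2\si}}{1-b}\Big),$$
with $W_+=0$ where $W=0$. The $L^q$ norm of the difference in \eqref{dollard} is at most
$$C\ve t^{-\dl}+\|W\|_\infty\|\Xi(t)-\Xi_\infty\|_{L^q(\Omega_c)}+2\|W\|_{L^q(\mathbb R^d\setminus\Omega_c)} .$$
Letting $t\to\infty$ and then $c\to0$ proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Theorem \ref{t51}, Lemma \ref{approx} and the Arzel\`a--Ascoli theorem, we can let $\iota\to0$. We obtain $v=ae^{i\phi}$, where $(a,\phi)$ satisfies \eqref{hj}, \eqref{sys} and \eqref{pw} with $r=|a|$ and $a(0)=v_0$. The last bound in \eqref{pw} gives $|a(t)-v_0|\le CL^{-1}\jy^{-n}\le\frac12|v_0|$ for large $L$. This proves \eqref{two}.

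From now on, constants may depend on $L$. Since $\p_t\phi=-R^{-b}(\frac12|V|^2+|a|^{2\si})$, we have $\phi=O(R^{1-b})$ in $W^{J_0,\infty}$. Then \eqref{amp} shows that $a$ has a limit $a_\infty$, with $|a-a_\infty|\ls R^{-b}\jy^{-n}$. The function $h=\log|a|$ has bounded derivatives of orders $1,\dots,J_0$, and
$$\p_th=-R^{-2}\Big(\na\phi\cdot\na h+\frac12\Delta\phi+\frac12\im\frac{\Delta a}a\Big).$$
So $h-h_0=O(R^{-b})$ in $W^{J_0-2,\infty}$, where $h_0=\log|a_\infty|$.

Choose $b'<b$ with $j_*b'<1<(j_*+1)b'$. We claim that the functions defined by \eqref{iter} satisfy
\begin{equation}\label{ind}
\phi-\phi_j=O(R^{1-(j+1)b'}),\qquad h-h_j=O(R^{-(j+1)b'})\qquad\text{in }W^{J_0-2-3j,\infty}
\end{equation}
for $0\le j\le j_*-1$. Since $J_0\ge3j_*$, these spaces have order at least one. The case $j=0$ has just been proved.

Suppose that \eqref{ind} holds for $j$. Subtracting the equations for $\phi$ and $\phi_{j+1}$ gives, with the loss of one derivative,
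\begin{equation}\label{step}
\p_t(\phi-\phi_{j+1})=O(R^{-(j+2)b'}).
\end{equation}
If $j+2\le j_*$, integrating from $0$ to $t$ gives the first part of \eqref{ind} for $j+1$. Subtracting the equations for $h$ and $h_{j+1}$ then gives
$$\p_t(h-h_{j+1})=O(R^{-1-(j+2)b'})+O(R^{-2}),$$
with the loss of two more derivatives. Integrating from $t$ to $\infty$ gives the second part. This proves the claim.

For $j=j_*-1$ the right side of \eqref{step} is integrable in time. So $\phi-\phi_{j_*}$ converges uniformly, at a power rate, to a continuous real function $\phi_\infty$. Set $W=a_\infty e^{i\phi_\infty}$. Then $|W|=|a_\infty|$, and \eqref{asym2} follows.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AC} T. Alazard, R. Carles, Supercritical geometric optics for nonlinear Schr\"odinger equations, Arch. Ration. Mech. Anal. 194 (2009).
\bibitem{Ba} J. E. Barab, Nonexistence of asymptotically free solutions for a nonlinear Schr\"odinger equation, J. Math. Phys. 25 (1984).
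\bibitem{BCM} C. Besse, R. Carles, F. M\'ehats, An asymptotic preserving scheme based on a new formulation for NLS in the semiclassical limit, arXiv:1211.3391.
\bibitem{CCH} R. Carles, K. Carrapatoso, M. Hillairet, Large-time behavior of compressible polytropic fluids and nonlinear Schr\"odinger equation, Quart. Appl. Math. 80 (2022).
\bibitem{CHN} T. Cazenave, Z. Han, I. Naumkin, Asymptotic behavior for a dissipative nonlinear Schr\"odinger equation, arXiv:2007.13697.
\bibitem{CN} T. Cazenave, I. Naumkin, Modified scattering for the critical nonlinear Schr\"odinger equation, J. Funct. Anal. 274 (2018).
\bibitem{GO} J. Ginibre, T. Ozawa, Long range scattering for nonlinear Schr\"odinger and Hartree equations in space dimension $n\ge2$, Comm. Math. Phys. 151 (1993).
\bibitem{GV} J. Ginibre, G. Velo, Long range scattering and modified wave operators for some Hartree type equations II, Ann. Henri Poincar\'e 1 (2000).
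\bibitem{Gra} M. Grassin, Global smooth solutions to Euler equations for a perfect gas, Indiana Univ. Math. J. 47 (1998).
\bibitem{Gr} E. Grenier, Semiclassical limit of the nonlinear Schr\"odinger equation in small time, Proc. Amer. Math. Soc. 126 (1998).
\bibitem{HKN} N. Hayashi, E. I. Kaikina, P. I. Naumkin, Large time behavior of solutions to the generalized derivative nonlinear Schr\"odinger equation, Discrete Contin. Dynam. Systems 5 (1999).
\bibitem{HN} N. Hayashi, P. I. Naumkin, Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations, Amer. J. Math. 120 (1998).
\bibitem{KM} M. Kawamoto, H. Mizutani, Large-data modified wave operators for the defocusing nonlinear Schr\"odinger equation in one space dimension with subcritical long-range nonlinearity, arXiv:2609.12518.
\bibitem{LV} P.-L. Lions, C. Villani, R\'egularit\'e optimale de racines carr\'ees, C. R. Acad. Sci. Paris S\'er. I Math. 321 (1995).
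\bibitem{Oz} T. Ozawa, Long range scattering for nonlinear Schr\"odinger equations in one space dimension, Comm. Math. Phys. 139 (1991).
\bibitem{Se} D. Serre, Solutions classiques globales des \'equations d'Euler pour un fluide parfait compressible, Ann. Inst. Fourier 47 (1997).
\bibitem{SW} J. Shen, Y. Wu, Modified wave operators for nonlinear Schr\"odinger equations in the full subcritical long range regime, arXiv:2609.11095.
\bibitem{Ts} Y. Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups, Funkcial. Ekvac. 30 (1987).
\bibitem{XY} G. Xu, H. Yin, The global existence and large time behavior of smooth compressible fluid in an infinitely expanding ball, I: 3D Euler equations, arXiv:1706.01183.
\end{thebibliography}

\end{document}
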